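\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\rmi}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}

\begin{document}
\title{Failure of the ergodic hypothesis for the truncated Euler equation on the two dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two dimensional Euler equation on the square torus, truncated to the Fourier modes $|k|\le N$, is studied. It conserves the energy $E$, the enstrophy $Z$ and phase space volume. Kraichnan's theory of absolute equilibrium describes its time averages under the hypothesis that the flow is ergodic on the level sets of $(E,Z)$. We show that this hypothesis is false. For every sufficiently large $N$, and almost every value of $Z/E$ in an interval $(1,\Lambda_0)$ that does not depend on $N$, the level set contains a set of positive measure of quasi-periodic solutions that stay near one shear flow for all time. Along them, a fraction of the energy that is independent of $N$ never condenses on the lowest modes. The proof uses reversible KAM theory. The linear frequencies at a shear flow satisfy $N$ relations identically. We show by Galois theory that there are no others, and by a $p$-adic argument that the nonlinearity breaks the resulting resonances.
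\end{abstract}

\section{Introduction}\label{S:intro}

Our subject is the truncated Euler equation
\begin{equation}\label{E:euler}
\partial_t\omega+\Pi_N(\mathbf v\cdot\nabla\omega)=0,\qquad \mathbf v=(\partial_y\psi,-\partial_x\psi),\qquad -\Delta\psi=\omega,
\end{equation}
for $(x,y)\in\T^2=(\R/2\pi\Z)^2$. Here $N$ is a positive integer, $\Pi_N$ is the projection onto the Fourier modes $0<|k|\le N$, and $\omega=\Pi_N\omega$ is real. This is the system that a dealiased spectral code solves at zero viscosity. It preserves Lebesgue measure, as well as
\[
E=\frac12\sum_k\frac{|\hat\omega_k|^2}{|k|^2},\qquad Z=\frac12\sum_k|\hat\omega_k|^2 .
\]
Each regular level set of $(E,Z)$ therefore carries an invariant probability measure $\mu_{E,Z}$ with a smooth positive density, the microcanonical measure.

Following Lee's work in three dimensions \cite{Lee}, Kraichnan \cite{Kr67,Kr75} based a statistical theory of two dimensional flow on these two invariants, and predicted that energy condenses on the lowest modes. The assumption that identifies the statistics with the dynamics is the ergodic hypothesis, namely that $\mu_{E,Z}$ is ergodic. It has been tested numerically since the 1970s \cite{FO,BS,SSMK,KO}, with mostly favorable results once more than a few modes are kept, although persistent departures from equilibrium have also been reported \cite{VC}. Under this hypothesis, when $Z/E$ is near $1$, the time averaged energy of a fixed mode with $|k|>1$ is of order $(Z-E)/N^2$ \cite{vKAB}, and the condensation becomes complete as $N\to\infty$ \cite{BC}. The question also arises in the inviscid limit of the randomly forced Galerkin equations, where a random stirring is added in \cite{SW} to equilibrate the motion on each level set.

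The known obstructions to ergodicity do not apply to \eqref{E:euler} with $N$ large. Some truncations with very few modes have additional integrals \cite{Hald}. In a box with free-slip walls the lowest eigenvalue is simple, and the level sets are disconnected when $Z/E$ is small \cite{vKAB}, but on $\T^2$ they are connected. The untruncated equation has the Casimir invariants, which truncation does not respect. Closest in spirit to our result is Khanin's use of KAM theory to show that point vortex systems are not ergodic \cite{Khanin}. As far as we know, the hypothesis for \eqref{E:euler} at large $N$ has been neither proved nor disproved.

Every shear flow $\mathbf v=(U(y),0)$ is an equilibrium of \eqref{E:euler}. We will work near the profiles
\begin{equation}\label{E:profile}
U_\delta(y)=2\cos y+2\delta\cos3y,\qquad\text{for which}\qquad \frac ZE=\frac{1+9\delta^2}{1+\delta^2}.
\end{equation}
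Our main result is Theorem \ref{T:main}. It gives a constant $\Lambda_0>1$ such that, for all large $N$ and almost every ratio $Z/E\in(1,\Lambda_0)$, the measure $\mu_{E,Z}$ is not ergodic. More precisely, a set of solutions of positive $\mu_{E,Z}$-measure is quasi-periodic and remains as close as we wish to a multiple of $U_\delta$. These solutions keep energy close to $(Z-E)/8$ in the modes $(0,\pm3)$ forever, however large $N$ is.

In \S\ref{S:waves} we split the solution into a shear flow and roughly $\pi N^2/2$ waves. In \S\ref{S:stability} we show that the waves have real frequencies for $0<\delta<\delta_0$, with $\delta_0$ independent of $N$. Equation \eqref{E:euler} is reversible, and so KAM theory is available \cite{Moser,Sevryuk}. The difficulty is to verify nondegeneracy for every large $N$, with no free parameter in the equation. Moreover, the linear frequencies really are degenerate, since those with a given horizontal wave number sum to zero for every profile. This resembles Herman's resonance in the planetary problem \cite{Fejoz}. Proposition \ref{P:linear} in \S\ref{S:linear} shows that there are no further relations, and Proposition \ref{P:twist} in \S\ref{S:nonlinear} shows that the cubic normal form breaks the resonances. The invariant tori are obtained in \S\ref{S:tori}, with the standard iteration left to the appendix.

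Throughout, $N$ is assumed to be larger than a suitable absolute constant.

\section{Shear Flows and Waves}\label{S:waves}

Write
\[
\omega=-U'(y)+\sum_{0<|m|\le N}\omega_m(y)e^{\rmi mx},\qquad U(y)=\sum_{0<|d|\le N}u_de^{\rmi dy}.
\]
We identify $U$ with $u=(u_d)$. The function $\omega_m=\bar\omega_{-m}$ is a trigonometric polynomial of degree at most $M_m=\lfloor\sqrt{N^2-m^2}\rfloor$. We call the space of such polynomials \emph{column} $m$, and the indices $|l|\le M_m$ its \emph{sites}. We have $M_N=0$, and $\sqrt N\le M_m\le N-1$ for $1\le m<N$. Let $G_m=(m^2-\partial_y^2)^{-1}$, and let $\Pi$ denote truncation to the appropriate degree. Then \eqref{E:euler} becomes
\begin{equation}\label{E:split}
\dot\omega_m=-\rmi mA_m(U)\omega_m-\frac{\rmi}{2}\sum_{\substack{q+r=m\\ q,r\ne0}}B_{q,r}(\omega_q,\omega_r),\qquad
\dot U=-\rmi\sum_{m>0}m\,W_m(\omega_m,\omega_{-m}),
\end{equation}
where
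\begin{gather*}
A_m(U)f=\Pi\,[Uf+U''G_mf],\qquad W_m(f,h)=\Pi\,[(G_mf)h-(G_mh)f],\\
B_{q,r}(f,h)=\Pi\,[r(G_qf)'h-q(G_qf)h'+q(G_rh)'f-r(G_rh)f'].
\end{gather*}
All three operators preserve real valued functions, and $A_{-m}=A_m$. We use the bilinear pairing $\langle f,h\rangle=\sum_lf_lh_l$ of Fourier coefficients.

When the column is understood, we put
\[
M=M_m,\qquad D=2M+1,\qquad \lambda_l=m^2+l^2,\qquad w(l,d)=1-\frac{d^2}{\lambda_l}.
\]
The $(l+d,l)$ entry of $A_m$ is $u_dw(l,d)$. We think of it as the weight of a \emph{hop} by $d$ from the site $l$. The polynomial $\chi_m(c,u)=\det(c-A_m(u))$ is then a sum over collections of disjoint cycles of hops. We allow complex $u$, and we say that we \emph{restrict to} certain hops when all other $u_d$ are set to zero.

Three elementary facts will be used repeatedly. First, $\operatorname{tr}A_m=0$. Second, if $u$ is even, meaning $u_d=u_{-d}$, then $A_m$ preserves the even and the odd functions, which we call the two \emph{sectors}. Third, $\chi_m$ is homogeneous, monic in $c$, and invariant under the translations $u_d\mapsto\tau^du_d$. Its monic factors inherit these properties. Hence
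\begin{equation}\label{E:nolinear}
\text{the only possible factor of $\chi_m$ of degree one is $c$,}
\end{equation}
and the same is true after restricting to any set of hops.

Let $\mathcal U$ be the open set of real profiles for which every $A_m$ has real and simple spectrum. On a small ball in $\mathcal U$, label the eigenvalues of $A_1,\dots,A_N$ as $c_a$, $a=1,\dots,J$, and let $m_a$ be the column of $a$. Choose real valued eigenfunctions $\phi_a$ that depend analytically on $U$, with dual basis $g_a$, and set
\begin{equation}\label{E:coords}
\omega_m=\sum_{m_a=m}z_a\phi_a,\qquad m>0.
\end{equation}
In the coordinates $(U,z)$ we have $\dot z_a=-\rmi m_ac_az_a+\mathcal O(|z|^2)$ and $\dot U=\mathcal O(|z|^2)$. The map $\omega(x,y)\mapsto\omega(-x,y)$, which reverses time, becomes $(U,z)\mapsto(U,\bar z)$.

\section{Linear Stability}\label{S:stability}

We first show that $\mathcal U$ accumulates at $U_\delta$. The spacing of the eigenvalues tends to zero as $N\to\infty$, so a direct perturbation argument would not be uniform in $N$. We use instead Arnold's quadratic form \cite{Arnold66}, and estimate the error that the truncation causes in its conservation.

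\begin{Proposition}\label{P:real}
There is a $\delta_0>0$, independent of $N$, such that for $0<\delta<\delta_0$ every $A_m(U_\delta)$ has real and simple spectrum in each sector.
\end{Proposition}

\begin{proof}
We may assume $1\le m<N$, and we write $A=A_m(U_\delta)$. All constants below are absolute. Let $q=2\cos2y-1$, so that $\cos3y=q\cos y$, and define
\[
R=-\frac{U_\delta}{U_\delta''}=\frac{1+\delta q}{1+9\delta q}=1+8\delta-16\delta\cos2y+\mathcal O(\delta^2),\qquad S=R-G_m.
\]
The Fourier coefficients $R_d$ vanish for odd $d$, and $|R_d|\le(C\delta)^{|d|/2}$ for $d\neq0$. Let $f^*$ have the coefficients $\bar f_l$. For small $\delta>0$,
\begin{equation}\label{E:positive}
\langle Sf,f^*\rangle\ge\sum_l\Big(1-\frac1{\lambda_l}+8\delta-C\delta^2\Big)|f_l|^2-16\delta\sum_l|f_l||f_{l+2}|\ge\frac14\sum_{l\ne0}|f_l|^2 .
\end{equation}
Here we used $16\delta|f_0||f_{\pm2}|\le C\delta^2|f_0|^2+\frac18|f_{\pm2}|^2$. The untruncated version of $A$ is $\tilde A=-U_\delta''S$, so $\langle Sf,\tilde Ah\rangle$ is symmetric in $f$ and $h$.

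Fix a sector. Its eigenvalues satisfy $|c|\le3$. Row $l$ of the equation $Af=cf$ reads
\begin{equation}\label{E:row}
w(l-1,1)f_{l-1}=cf_l-w(l+1,1)f_{l+1}-\delta w(l-3,3)f_{l-3}-\delta w(l+3,3)f_{l+3}.
\end{equation}
We solve all rows of the sector but one, in terms of $f_M$. Take the rows $l\ge1$ in the even sector and $l\ge2$ in the odd sector. Except in the even sector of column $1$, these have $w(l-1,1)\ge1/2$. For $|c|\le4$ they then define a contraction in the norm $\max_{l\ge0}20^{l-M}|f_l|$, and their solutions are $f=f_M\Phi(c)$ with $|\Phi_l|\le20^{M-|l|}$.

In the even sector of column $1$ we have $w(0,1)=0$. The same contraction applies to the rows $l\ge2$, and gives $f_l=f_M\tilde\Phi_l+\delta f_0\Psi_l$ for $l\ge1$, where
\[
|\tilde\Phi_l|\le20^{M-l},\qquad|\Psi_l|\le C20^{-l},\qquad \Psi_2=10+\mathcal O(\delta),\qquad\Psi_1=20c+\mathcal O(\delta).
\]
After substitution, the coefficient of $f_0$ is $\delta(20c^2-8+\mathcal O(\delta))$ in row $1$ and $c+\mathcal O(\delta)$ in row $0$. We determine $f_0$ from row $1$ on the region $|c|\le1/2$, and from row $0$ on the region $1/4\le|c|\le4$.

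In all cases, given an eigenvalue $c$, we obtain a function $\Phi$ that is analytic on a region containing the discs of radius $1/8$ about $c$ and $\bar c$. It satisfies
\[
\Phi_M=1,\qquad\Phi(\bar c)=\Phi(c)^*,\qquad|\Phi_l|\le C20^{M-|l|}\ \ (l\neq0),\qquad|\Phi_0|\le C20^M/\delta,
\]
and $\Phi(c)$ spans the eigenspace. The vector $(\tilde A-A)\Phi$ is bounded and supported on $M<|l|\le M+3$. By the decay of $R_d$,
\[
\beta(c,c'):=\langle S\Phi(c),(\tilde A-A)\Phi(c')\rangle=\langle R\Phi(c),(\tilde A-A)\Phi(c')\rangle=\mathcal O(\delta).
\]
The symmetry noted above gives
\begin{equation}\label{E:defect}
\langle S\Phi(c),A\Phi(c')\rangle-\langle S\Phi(c'),A\Phi(c)\rangle=\beta(c',c)-\beta(c,c').
\end{equation}
For $c'=\bar c$, the right side is $\mathcal O(\delta|c-\bar c|)$ by Cauchy's estimate, while the left side has modulus at least $|c-\bar c|/2$ by \eqref{E:positive}. Thus $c$ is real. If $c$ had a generalized eigenvector, we could normalize it to vanish at the site $M$, and the solved rows would force it to equal $\Phi'(c)$. Differentiating \eqref{E:defect} at $c'=c$ would then give $\langle S\Phi(c),\Phi(c)\rangle=\mathcal O(\delta)$, which contradicts \eqref{E:positive}.
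\end{proof}

\begin{Lemma}\label{L:sectors}
Let $1\le m<N$. For all even $u$ outside a proper algebraic subset, the two sectors of $A_m(u)$ have no common eigenvalue.
\end{Lemma}

\begin{proof}
For $m\ge2$, the matrix $A_m(2\cos y)$ is tridiagonal with positive off-diagonal entries, so its spectrum is simple. Let $m=1$, and suppose the claim fails. The characteristic polynomials of the sectors then have a common factor. Hence there is a common eigenvalue $c$ at $2\cos y$ such that every nearby even profile has a common eigenvalue near $c$.

At $2\cos y$, the odd sector is a tridiagonal matrix $A^o$ on the sites $1,\dots,M$, with simple spectrum. The even sector is $A^o$ bordered by a zero column and by the row $f\mapsto f_1$. Let $\phi$ and $g$ be right and left eigenvectors of $A^o$ for $c$, with $\phi_1=g_1=1$. Then $g_2=2c$.

If $c\ne0$, these extend to the even sector by $\phi_0=1/c$ and $g_0=0$. When $u_{\pm2}=t$ is added, the derivatives in $t$ of the even and odd eigenvalues differ by
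\[
\frac{2w(1,2)+g_2w(0,2)\phi_0}{\langle g,\phi\rangle}=\frac{-8}{\langle g,\phi\rangle}\ne0 .
\]
If $c=0$, then $g_3=-1$, and we add $u_{\pm3}=t$. The determinant of the even sector is a nonzero multiple of $t\,\phi_1g_3+\mathcal O(t^2)$. Its double eigenvalue $0$ therefore splits into two of order $|t|^{1/2}$, while the odd eigenvalue is $\mathcal O(t)$. Both cases give a contradiction.
\end{proof}

Since having real and simple spectrum in a sector is an open condition, we conclude that
\begin{equation}\label{E:full}
\text{for $0<\delta<\delta_0$, almost every real even profile near $U_\delta$ lies in $\mathcal U$.}
\end{equation}

\section{Linear Frequencies}\label{S:linear}

The goal of this section is Proposition \ref{P:linear}, which states that the traces generate all linear relations among the functions $c_a(u)$. We regard the $c_a$ as algebraic over the field $\C(u)$.

We begin with some explicit blocks. Let $2j\le N$, and restrict to the hops $\pm j,\pm2j$. Each column splits into blocks, one for each residue class modulo $j$. We call the block containing the site $0$ \emph{central}, and we write $\nu=m^2/j^2$.

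A block with three sites $l-j,l,l+j$ has the characteristic polynomial
\begin{equation}\label{E:cubic}
c^3-(S_1u_ju_{-j}+S_2u_{2j}u_{-2j})\,c-(C_+u_j^2u_{-2j}+C_-u_{-j}^2u_{2j}),
\end{equation}
with $S_1,S_2\in\Q$ and $C_\pm=w(l\mp j,j)\,w(l,j)\,w(l\pm j,2j)$. Note that
\begin{equation}\label{E:asym}
C_+-C_-=3j^2w(l,j)\Big(\frac1{\lambda_{l-j}}-\frac1{\lambda_{l+j}}\Big).
\end{equation}
For a central block,
\begin{equation}\label{E:central}
S_1=2\,\frac{\nu-1}{\nu+1},\qquad S_2=\Big(\frac{\nu-3}{\nu+1}\Big)^2,\qquad C_\pm=\frac{(\nu-1)(\nu-3)}{(\nu+1)^2}.
\end{equation}
Since $\nu$ is a rational square, these are nonzero when $m\ne j$.

A central block with five sites occurs when $M=N-1=2j$, in which case $\nu=\mathcal O(1/N)$. For $u_{\pm j}=1$, $u_{2j}=0$ and $u_{-2j}=t$, its characteristic polynomial is
\begin{equation}\label{E:quintic}
c\,(c^2-x_2)(c^2-x_2-2x_1)-tQ(c),\qquad x_1=\frac{\nu-1}{\nu+1},\quad x_2=\frac{\nu(\nu+3)}{(\nu+1)(\nu+4)},
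\end{equation}
where the three cycles of length three give
\begin{equation}\label{E:Q}
Q(c)=\frac{2(\nu-3)(\nu+2)}{(\nu+1)(\nu+4)}(c^2-x_2)+\frac{(\nu-1)(\nu-3)}{(\nu+1)^2}c^2=\frac{9\nu}4\big(1-3c^2+\mathcal O(\nu)\big).
\end{equation}

\begin{Lemma}\label{L:det}
The determinant of a block with four sites is not identically zero. If $1\le m\le N/10$ and $j=\lfloor N/2\rfloor$, then $\det A_m$, restricted to the hops $\pm j,\pm2j$, is not identically zero.
\end{Lemma}

\begin{proof}
For four sites, the coefficients of $(u_ju_{-j})^2$ and $(u_{2j}u_{-2j})^2$ are $\prod_l w(l,j)$ and $\prod_l w(l,2j)$. If both vanish, then $m^2+l_1^2=j^2$ and $m^2+l_2^2=4j^2$ for some $l_1,l_2\ge0$ with $l_2\equiv\pm l_1\pmod j$. From $(l_2-l_1)(l_2+l_1)=3j^2$ we get $j<l_2-l_1\le\sqrt3j\le l_2+l_1<3j$. This leaves only $l_1+l_2=2j$, which gives $16m^2=15j^2$ and is impossible.

For the second claim, all blocks have three, four or five sites. The middle site of a block of three has $|l|<N-M$, so $\lambda_l<j^2$ and $w(l,j)\ne0$. By \eqref{E:asym} and \eqref{E:central}, $C_+$ and $C_-$ are not both zero. A block of five has $Q(0)\ne0$.
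\end{proof}

The next proof requires some care, because the weight $w(l,d)$ vanishes whenever $m^2+l^2=d^2$.

\begin{Lemma}\label{L:irred}
For $1\le m<N$, the polynomial $\chi_m$ is irreducible over $\C(u)$.
\end{Lemma}

\begin{proof}
Let $M<d\le\min(N,2M)$ be coprime to $D$, and restrict to the hops $-d$ and $D-d$. These form a single cycle through all the sites. If none of its weights vanishes, then $\chi_m=c^D-\kappa u_{-d}^{D-d}u_{D-d}^{d}$ with $\kappa\ne0$, which is irreducible. Since a factorization of $\chi_m$ would survive the restriction, we are then done.

Suppose $m\ge N^{3/5}$. Then $d$ ranges over an interval of length at least $N^{1/5}/2$, which contains at least $N^{1/5-o(1)}$ integers coprime to $D$. A weight can vanish only if $d^2-m^2$ or $(D-d)^2-m^2$ is a square. By the divisor bound for $m^2$, this excludes only $N^{o(1)}$ values of $d$.

Suppose now that $m<N^{3/5}$, and take $d=M+1$. A zero weight occurs only at a site $l\le0$ with $l^2=M^2-m^2$, or at a site $l'>0$ with $l'^2=(M+1)^2-m^2$. Such sites have modulus greater than $0.9M$. They cannot both occur, since $l'^2-l^2=2M+1$ would force $|l|=M$. We may thus assume that exactly one weight vanishes, and in particular that $m\ge2$.

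List the sites along the cycle as $l_1,\dots,l_D$, with weights $e_1,\dots,e_D$ and $e_D=0$. Set $u_M=u_{-M-1}=1$, and add the hop $u_{-1}=t$. Since $2M\equiv-1\pmod D$, this hop advances two steps along the cycle, and it is available at every site except $-M$. A collection of disjoint cycles that uses it $r\ge1$ times therefore covers exactly $D-r$ sites. Hence
\[
\chi_m=c\Big(c^{D-1}-\sum_{r\ge1}\kappa_rt^rc^{r-1}\Big),\qquad \kappa_1=e_2\cdots e_{D-2}\,\big[e_1w(l_{D-1},1)+e_{D-1}w(l_D,1)\big].
\]
The sites $l_1$ and $l_{D-1}=l_1+1$ have modulus at most $0.1M+2$, so $e_1$ and $e_{D-1}$ are both negative. As $w(\cdot,1)>0$, we get $\kappa_1\ne0$, and the second factor is irreducible by Eisenstein's criterion. If the unrestricted $\chi_m$ were reducible, it would therefore have a factor of degree one. This is excluded by \eqref{E:nolinear} and Lemma \ref{L:det}.
\end{proof}

\begin{Lemma}\label{L:prim}
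For $1\le m<N$, the Galois group of $\chi_m$ acts primitively on the roots.
\end{Lemma}

\begin{proof}
It is enough to find a specialization with a factor $c^h-sc-t$, where $s,t$ are independent variables and $h>D/2$. Indeed, this factor has Galois group $S_h$, since $c^h-sc$ has simple critical points with distinct critical values, and its roots are simple roots of the specialized $\chi_m$. The Galois group of $\chi_m$ then has a subgroup that preserves a set of $h$ roots and acts on it as $S_h$. An invariant partition must have either a part with at least $h$ elements, or at least $h$ parts. By Lemma \ref{L:irred} its parts have equal size, so it is trivial.

Take $u_1=1$, $u_{-d}=s$ and $u_{-d-1}=t$, with no other hops. Every cycle is an interval of sites. For $d\ge M$ no two cycles are disjoint, and so
\[
\chi_m=c^{D-d-2}\big(c^{d+2}-\kappa_dsc-\kappa_{d+1}t\big),\qquad\kappa_d=\sum_{l=d-M}^{M}w(l,d)\prod_{i=l-d}^{l-1}w(i,1).
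\]
If $m>M+1$, take $d=M$, so that all the weights are positive. If $2\le m\le M+1$, then $M>0.7N$, and we take $d=N-1$. In $\kappa_{N-1}$ and $\kappa_N$, the products lie between a positive constant and $1$. The first term has $w(l,d)\le-1/2$. At most two terms are positive, and these are at most $2/N$. Thus both coefficients are negative.

If $m=1$, then $w(0,1)=0$, and the sites $-M,\dots,0$ give a factor of $\chi_1$. For $d=M-1$ this factor is $c^{M+1}-\kappa sc-\kappa't$, where $\kappa$ and $\kappa'$ are sums of negative terms.
\end{proof}

\begin{Proposition}\label{P:linear}
If $n\in\C^J$ and $\sum_an_ac_a(u)$ vanishes identically, then $n$ is constant on each column.
\end{Proposition}

\begin{proof}
The space of relations is invariant under the Galois group. Call two labels in a column equivalent if every relation takes the same value on both. By Lemma \ref{L:prim}, in each column either all labels are equivalent or no two are. Let $\mathcal M$ be the set of columns $m<N$ of the second kind, and suppose that it is not empty. A generic relation is injective on each column of $\mathcal M$. After subtracting traces, we may assume that it vanishes on all other columns.

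Let $m=\min\mathcal M$, so that $M=M_m$ is maximal. We distinguish two cases.
\begin{itemize}
\item[(i)] Unless $M=N-1$ is even, there is a $j\ne m$ with $M/2<j\le\min(M,N/2)$. One can take $j=\lfloor M/2\rfloor+1$, or the next integer if this equals $m$. Restrict to the hops $\pm j,\pm2j$. The central block of column $m$ has three sites, and all blocks in $\mathcal M$ have at most four.
\item[(ii)] If $M=N-1=2j$, use the specialization in \eqref{E:quintic}. All blocks have at most four sites, apart from central blocks with five.
\end{itemize}
The relation persists for some labeling of the specialized roots, since its product over all labelings is a polynomial in $u$.

In case (i), let $\Delta$ be the discriminant of the central cubic \eqref{E:cubic}. It is squarefree. Indeed, at $u_{-j}=0$ its only repeated factor is $u_{-2j}^2$, at $u_j=0$ its only repeated factor is $u_{2j}^2$, and no linear form reduces to nonzero multiples of both $u_{-2j}$ and $u_{2j}$. The cubic is irreducible by \eqref{E:nolinear}, so its Galois group is $S_3$. In case (ii), \eqref{E:quintic} and \eqref{E:Q} express $t$ as a rational function of $c$ of degree five, with a triple pole at infinity and two simple poles. The Galois group is transitive and contains a three-cycle, so it is $A_5$ or $S_5$.

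In both cases, the roots of the central block span an irreducible representation $V$ of the Galois group, of dimension two or four. Since $n$ is injective on the column, the block contributes a nonzero element of $V$ to the relation. The other blocks must cancel it. Hence $V$ occurs in the permutation representation on the roots of some other block.

In case (ii), that block has five sites and the same splitting field. All subgroups of index five in $A_5$ or $S_5$ are conjugate, so the two rational functions differ by a M\"obius transformation of $c$. This fixes the triple pole, and the zeros of each function sum to zero, so it is a dilation. The ratio $x_2/(x_2+2x_1)=-3\nu/8+\mathcal O(\nu^2)$ is therefore the same for both blocks. It is injective for small $\nu$, so the blocks coincide, which is a contradiction.

In case (i), the Galois group of the other block is a subgroup of $S_4$ that maps onto $S_3$. It is not $S_4$, whose permutation representation has no irreducible constituent of dimension two. It is therefore $S_3$. The block cannot have four sites, because a fixed root is excluded by \eqref{E:nolinear} and Lemma \ref{L:det}. So it is a cubic with the same splitting field. Its discriminant is $\Delta$ times a square, and hence a constant multiple of $\Delta$. Comparing coefficients, we find that this cubic has $C_+=C_-\ne0$ and the same ratio $S_2/S_1$. By \eqref{E:asym} it is the central block of a column $m'\ne m$. With $\nu'=m'^2/j^2$, \eqref{E:central} gives
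\[
\frac{(\nu-3)^2}{\nu^2-1}=\frac{(\nu'-3)^2}{\nu'^2-1},\qquad\text{and so}\qquad5(\nu+\nu')=3(1+\nu\nu').
\]
Both $\nu+\nu'$ and $1+\nu\nu'$ are sums of two rational squares, and so contain the prime $3$ to an even power. This is again a contradiction.
\end{proof}

A monomial in \eqref{E:split} is invariant under translation in $x$, so only relations with zero total wave number cause resonances. These form the space
\[
\mathcal R=\Big\{n\in\R^J:\ n\text{ is constant on each column and }\sum_an_am_a=0\Big\}.
\]
A nonzero element of $\mathcal R$ involves a column other than $N$. Hence
\begin{equation}\label{E:order}
|n|_1\ge\sqrt N\qquad\text{for all nonzero }n\in\mathcal R\cap\Z^J.
\end{equation}

\section{Nonlinear Frequencies}\label{S:nonlinear}

By \eqref{E:order}, for $U$ outside finitely many hypersurfaces we can remove the nonresonant quadratic and cubic terms, preserving reversibility. This gives the normal form
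\begin{equation}\label{E:nf}
\dot z_b=-\rmi\Big(m_bc_b+\sum_aT_{ba}|z_a|^2\Big)z_b+\mathcal O(|z|^4),\qquad\dot U=\mathcal O(|z|^4).
\end{equation}
For $m_a=m$ and $m_b=r$, the coefficient is $T_{ba}=T_{ba}^{0}+T_{ba}^{+}+T_{ba}^{-}$, where
\begin{align}
T^0_{ba}&=\frac{m\,\langle g_b,A_m(W_m(\phi_b,\phi_a))\phi_a\rangle}{c_b-c_a},\label{E:T0}\\
T^\pm_{ba}&=\Big\langle g_b,B_{\mp m,r\pm m}\Big(\phi_a,\big(rc_b\pm mc_a-(r\pm m)A_{r\pm m}\big)^{-1}B_{\pm m,r}(\phi_a,\phi_b)\Big)\Big\rangle.\label{E:Tpm}
\end{align}
The term $T^0_{ba}$ is present only if $r=m$ and $b\ne a$. The term $T^\pm_{ba}$ is present only if $0<|r\pm m|\le N$, and $T^+_{aa}$ carries an additional factor $1/2$.

To see this, note that the monomials $z_az_b$ and $\bar z_az_b$ force the columns $r\pm m$, and that the response interacts with the wave $a$ to give \eqref{E:Tpm}. Next, since the basis in \eqref{E:coords} depends on $U$, the equation for $\dot z_b$ contains $-z_a\langle g_b,\mathrm d\phi_a[\dot U]\rangle$. For $a\neq b$ this equals $z_a\langle g_b,A_m(\dot U)\phi_a\rangle/(c_b-c_a)$, and the term $-\rmi mz_b\bar z_aW_m(\phi_b,\phi_a)$ of $\dot U$ gives \eqref{E:T0}. Because $W_m(\phi_a,\phi_a)=0$, the motion of $U$ produces no other resonant cubic terms.

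Suppose that the numbers $n_1,\dots,n_N$, one for each column, satisfy
\begin{equation}\label{E:twist}
\sum_{r=1}^Nn_r\sum_{m_b=r}T_{ba}\equiv0\qquad\text{for every }a.
\end{equation}
This identity is algebraic and homogeneous in $\phi_a$, so it extends to complex $u$ and to all branches of the eigenvalues. We will show that $n_m=0$ by finding a pole of \eqref{E:T0} that nothing else can cancel.

\begin{Lemma}\label{L:pole}
Assume \eqref{E:twist}, and let $1\le m<N$. Let $u$ be a complex profile with $u_d=u_{-d}$ for $|d|\le2M_m$. Suppose that $c_*$ is a simple eigenvalue in each sector of $A_m(u)$, with eigenvectors $\phi^e,\phi^o$ and odd left eigenvector $g^o$, and that
\begin{itemize}
\item[(a)] $\langle g^o,A_m(W_m(\phi^o,\phi^e))\phi^e\rangle\ne0$;
\item[(b)] whenever $n_r\ne0$ and $0<|r\pm m|\le N$, there are no eigenvalues $c$ of $A_r(u)$ and $c'$ of $A_{r\pm m}(u)$ with $rc\pm mc_*=(r\pm m)c'$.
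\end{itemize}
Then $n_m=0$.
\end{Lemma}

\begin{proof}
Suppose $n_m\neq0$. By Lemma \ref{L:sectors}, we can approach $u$ through profiles with the same symmetry, for which the even and odd eigenvalues $c_a$ and $c_{a'}$ near $c_*$ are distinct. Their left and right eigenvectors converge.

The sums over $b$ in \eqref{E:twist} have the form
\[
\sum_b\langle g_b,F(c_b)\phi_b\rangle=\frac1{2\pi\rmi}\oint\operatorname{tr}\big[F(\zeta)(\zeta-A_r)^{-1}\big]\,\mathrm d\zeta .
\]
The right side makes sense even when $A_r$ has multiple eigenvalues, and \eqref{E:twist} continues to hold in this form. By (b), the sums of the terms \eqref{E:Tpm} stay bounded, as does the correction to $T^+_{aa}$. The sum of the terms \eqref{E:T0} over $b\ne a,a'$ is bounded too, since the rest of the spectrum stays away from $c_*$. By (a), the one remaining term $n_mT^0_{a'a}$ is unbounded. This contradicts \eqref{E:twist}.
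\end{proof}

Condition (b) involves a very large number of algebraic numbers. We verify it by making $c_*$ large with respect to a suitable prime. The prime is provided by Chebyshev's classical argument for the greatest prime factor of $\prod(l^2+1)$.

\begin{Lemma}\label{L:prime}
If $M=M_m\ge N/5$, then there is a site $l\in[3M/4,M]$, with $3\nmid l$, such that $m^2+l^2$ has a prime factor $p>5N$.
\end{Lemma}

\begin{proof}
Let $l$ run over the integers congruent to $1$ modulo $3$ in this interval. Their number $L$ is at least $N/70$, and $\sum_l\log(m^2+l^2)\ge2L\log N-\mathcal O(N)$. Write $m^2+l^2=\gcd(m,l)^2h_l$. Summing over prime powers,
\[
\sum_l\log\gcd(m,l)\le\sum_{q^e\mid m}\Big(\frac L{q^e}+1\Big)\log q=\mathcal O(N\log\log N).
\]
Apart from at most one factor $2$, the primes dividing $h_l$ satisfy $q\equiv1\pmod4$. If $q^e\mid h_l$, then $q^e\le N^2$ and $l\equiv\pm m\sqrt{-1}\pmod{q^e}$. If all these primes were at most $5N$, Mertens' theorem for the progression $1$ modulo $4$ would give
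\[
\sum_l\log h_l\le\mathcal O(N)+\sum_{q\le5N,\ q\equiv1\,(4)}\Big(\frac{2L\log q}{q-1}+4\log N\Big)=L\log N+\mathcal O(N).
\]
These estimates are incompatible for large $N$.
\end{proof}

\begin{Lemma}\label{L:long}
Assume \eqref{E:twist}. If $M_m\ge N/5$, then $n_m=0$.
\end{Lemma}

\begin{proof}
Take $l$ and $p$ from Lemma \ref{L:prime}, and let $\rho=m^2+l^2$. Embed $\bar\Q$ in $\bar\Q_p$, with valuation $v$ normalized by $v(p)=1$. Congruences below are modulo $p$.

Call a site $l'$ of column $r$ \emph{singular} if $p\mid r^2+l'^2$. Since $p>5N$, we then have $v(r^2+l'^2)=1$. For the same reason, a column has at most one pair $\pm l'$ of singular sites, with $l'\ne0$, and $l'\ne\pm l$ if $r\ne m$. We will choose an even profile $u$, with $v(u_d)\ge0$, that is supported on the hops $\pm d$ for
\[
d\in\mathcal H=\{d\in3\Z:\ M/4<d\le M\}.
\]
For $d\in\mathcal H$, the site $l-d$ belongs to column $m$, and $l+d$ does not.

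\emph{Column $m$.} This splits into three blocks modulo $3$. The central block has integral entries, and the other two are mirror images. In the block of $l$, the only singular site is $l$. For $v(c)<0$ we can solve for the other components of an eigenvector by a Neumann series, and the eigenvalue equation becomes
\begin{equation}\label{E:loops}
\rho c=\sum_{i\ge2}H_i(u)\,c^{1-i}.
\end{equation}
Here $H_i$ is $\rho$ times the total weight of the paths from $l$ that first return to $l$ after $i$ hops. It is a polynomial in the $u_d$, $d\in3\Z$, with $p$-integral coefficients. Normalize the right and left eigenvectors by $\phi_l=\rho$ and $g_l=1$. Their other components are power series in $c^{-1}$, with integral coefficients and no constant term. Moreover,
\[
\Gamma_d:=\langle g,A_m(e^{\rmi dy})\phi\rangle=\sum_{i\ge2}c^{1-i}\,\partial_dH_i,\qquad\partial_d=\partial/\partial u_d .
\]

Let $\check\phi$ and $\check g$ be the mirror images of $\phi$ and $g$, and put $\phi^{e}=\phi+\check\phi$, $\phi^o=\phi-\check\phi$ and $g^o=g-\check g$. The function $W=W_m(\phi,\check\phi)$ is odd, and its coefficients are
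\[
W_d=\sum_{i-i'=d}\phi_i\phi_{i'}\Big(\frac1{\lambda_i}-\frac1{\lambda_{i'}}\Big),\qquad d\in3\Z,\quad|d|\le N.
\]
The quantity in Lemma \ref{L:pole}(a) equals $4\sum_{d>0}W_d(\Gamma_d-\Gamma_{-d})$. For $d>0$, the series for $W_d$ begins with $c^{-1}$, with a coefficient congruent to $-d^2u_d$. Since $H_2$ is a combination of the products $u_du_{-d}$, it does not contribute to $\Gamma_d-\Gamma_{-d}$. The quantity in (a) is therefore $4c^{-3}(P(u)+\mathcal O(c^{-1}))$, where
\[
P\equiv-\sum_{d\in\mathcal H}d^2u_d\,(\partial_d-\partial_{-d})H_3 .
\]

We now compute modulo $p$, in the variables $u_d=u_{-d}$, $d\in\mathcal H$. Since $w(l-d,d)\equiv2l/(2l-d)$,
\[
H_2\equiv-\sum_{d\in\mathcal H}\frac{2ld^2}{2l-d}\,u_d^2,
\]
which is an irreducible quadratic form over $\bar{\mathbb F}_p$. Fix $d$ with $d,2d\in\mathcal H$. The monomial $u_d^2u_{2d}$ comes only from the cycle $l\to l-d\to l-2d\to l$ and from its reverse. Their coefficients in $H_3$ are
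\[
t_1\equiv-\frac{2ld^2}{2l-d}\cdot\frac l{l-d},\qquad t_2\equiv-\frac{2ld^2}{2l-d}\cdot\frac{4l-3d}{l-d}.
\]
So the coefficient of $u_d^2u_{2d}$ is $t_1+t_2$ in $H_3$, and $2d^2(t_2-t_1)$ in $P$. Neither vanishes, because $0<5l-3d<p$ and $0<3(l-d)<p$. Neither $H_3$ nor $P$ contains a cube of a variable, whereas every nonzero cubic multiple of $H_2$ does. Hence $H_2$ divides neither $H_3$ nor $P$.

\emph{The other columns.} Consider a sector of a column $r\ne m$, of dimension $h$. If there is no singular site, or if no hop is available from it, then the matrix and its eigenvalues are integral. Otherwise let $l'>0$ be the singular site, and let $\rho'=r^2+l'^2$. The characteristic polynomial, multiplied by $\rho'$, is
\begin{equation}\label{E:newton}
\rho'c^h-a_1c^{h-1}-a_2c^{h-2}-\cdots,
\end{equation}
with integral coefficients. We claim that $H_2$ does not divide both $a_1$ and $a_2$ modulo $p$.

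If $2l'\in\mathcal H$, then $a_1\equiv\pm4l'^2u_{2l'}$, and the claim holds. If not, let $d\in\mathcal H\setminus\{l'\}$. The coefficient of $u_d^2$ in $a_2$ is congruent to
\[
-\frac{8l'^2d^2}{4l'^2-d^2},\qquad-\frac{2l'd^2}{2l'-d},\qquad\text{or}\qquad0,
\]
according as both of $l'\pm d$, only $l'-d$, or neither belong to the column. Some such coefficient is nonzero, since one of the two smallest hops is available and differs from $l'$. If $a_2$ were a multiple of $H_2$, they would all be nonzero. Then one of $(2l-d)/(4l'^2-d^2)$ and $(2l-d)/(2l'-d)$ would take the same nonzero value at three different $d$. As $l'\not\equiv l$, this is impossible, and the claim follows.

\emph{The choice of $u$.} By irreducibility, the quadric $H_2=0$ has a point over $\bar{\mathbb F}_p$ at which $H_3\ne0$, $P\neq0$, and $(a_1,a_2)\ne0$ for every sector considered above. Lift its nonzero coordinates to roots of unity of order prime to $p$. This defines an algebraic profile $u$ with coordinates in $K$, the maximal unramified extension of $\Q_p$.

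Now $v(H_2)\ge1$ and $v(H_3)=0$. Thus \eqref{E:loops} has exactly three roots of negative valuation. They are simple, they have valuation $-1/3$, and their ratios reduce to the cube roots of unity. Let $c_*$ be one of them. It is simple in each sector, and (a) holds because $v(P)=0$.

By the Newton polygon of \eqref{E:newton}, each sector of any other column has at most two eigenvalues of negative valuation. These lie in $K(\sqrt p)$, the only quadratic extension of $K$. An integer combination of eigenvalues from columns other than $m$ therefore has a valuation that is either nonnegative or in $\frac12\Z$. In particular, it cannot equal $mc_*$. This proves (b), except when the two columns involved are $m$ and $2m$. In that case the resonance reads $c_*+c=2c'$, with $c$ in column $m$ and $c'$ in column $2m$. But $v(c_*+c)=-1/3$ for every eigenvalue $c$ of column $m$, since $-1$ is not a cube root of unity modulo $p$. So (b) holds, and Lemma \ref{L:pole} applies.
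\end{proof}

\begin{Proposition}\label{P:twist}
If $n\in\mathcal R$ and $\sum_bn_bT_{ba}\equiv0$ for every $a$, then $n=0$.
\end{Proposition}

\begin{proof}
Write $n_r$ for the value of $n$ on column $r$. By Lemma \ref{L:long}, $n_r=0$ unless $M_r<N/5$, in which case $r>0.97N$. Let $m<N$ be such a column, and note that $m>4M$. Put
\[
c_*=\sqrt{w(0,M)\,w(M,M)},\qquad u_{\pm M}=1,\qquad u_{\pm2M}=-\frac{c_*}{w(M,2M)} .
\]
On the central block $\{-M,0,M\}$, the eigenvalues are $c_*,c_*,-2c_*$, and
\[
\phi^e=(1,\phi_0,1),\qquad\phi^o=g^o=(-1,0,1),\qquad\phi_0=2w(M,M)/c_* .
\]
The other blocks have eigenvalues with $c^2=w(l,M)w(M-l,M)$, $0<l<M$. These differ from $c_*$, because $l\mapsto\log w(l,M)$ is strictly convex on $[0,M]$ when $m>4M$. The quantity in Lemma \ref{L:pole}(a) is $2w(0,M)\phi_0^2(\lambda_M^{-1}-\lambda_0^{-1})\ne0$.

To arrange (b), add the hops $\pm j,\pm2j$ with $j=\lfloor N/2\rfloor$. They are too long to affect any column with $M_r<N/5$. For such $r$ we have $r+m>N$ and $|r-m|\le N/10$. So (b) asks only that $\det(A_{r-m}-\zeta)\ne0$ for finitely many $r\ne m$ and finitely many fixed numbers $\zeta$. As a polynomial in the added hops, this determinant has a nonzero part of top degree, by Lemma \ref{L:det}. A generic choice therefore satisfies (b), and $n_m=0$.

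Finally, $\sum_an_am_a=0$ gives $n_N=0$.
\end{proof}

\section{Invariant Tori}\label{S:tori}

It is convenient to use a frame that moves in the $x$ direction with speed $\gamma$, and to treat $\gamma$ as a variable with $\dot\gamma=0$. This only replaces the frequencies in \eqref{E:nf} by $\Omega_a=m_a(c_a-\gamma)$. By Proposition \ref{P:linear}, $n\cdot\Omega\equiv0$ holds exactly when $n\in\mathcal R$. Set
\[
z_a=\epsilon\alpha_ae^{-\rmi\theta_a},\qquad I_a=\alpha_a^2,\qquad Y=(U,\gamma,\alpha).
\]
Let $\mathcal B$ be a small closed ball of values of $Y$, on which $U\in\mathcal U$, all $\alpha_a>0$, and the normal form \eqref{E:nf} is defined. On $\T^J\times\mathcal B$ we have
\begin{equation}\label{E:polar}
\dot\theta=\Omega+\epsilon^2TI+\mathcal O(\epsilon^3),\qquad\dot Y=\mathcal O(\epsilon^3).
\end{equation}
By reversibility, $\dot\theta$ is even and $\dot Y$ is odd in $\theta$.

\begin{Proposition}\label{P:kam}
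As $\epsilon\to0$, there are compact subsets of $\T^J\times\mathcal B$, of relative measure tending to $1$, that consist of initial data of quasi-periodic solutions. Along these solutions, $\sup_t|Y(t)-Y(0)|=o(1)$ uniformly.
\end{Proposition}

\begin{proof}
We check here the nondegeneracy condition. Decompose a nonzero $n\in\Z^J$ as $n'+n''$, with $n'\perp\mathcal R$ and $n''\in\mathcal R$, and let $\sigma_n=|n'|+\epsilon^2|n''|\ge\epsilon^2|n|$. If $\varpi=\Omega+\epsilon^2TI+\mathcal O(\epsilon^3)$, then
\[
\sigma_n^{-1}\,n\cdot\varpi=e'\cdot\Omega+e''\cdot TI+\mathcal O(\epsilon),\qquad e'\perp\mathcal R,\quad e''\in\mathcal R,\quad|e'|+|e''|=1.
\]
By Propositions \ref{P:linear} and \ref{P:twist}, none of the analytic functions $e'\cdot\Omega+e''\cdot TI$ vanishes identically. They form a compact family. Hence there is an $h\ge1$ such that the largest of their derivatives of orders $0,\dots,h$ is bounded below in modulus, uniformly on $\mathcal B$.

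A function on a ball that has this property, and is bounded in $C^{h+1}$, has modulus less than $t$ on a set of measure at most $Ct^{1/h}$. This is Pyartli's estimate \cite{Pyartli,Russmann}. Consequently, if $\varpi-\Omega-\epsilon^2TI=\mathcal O(\epsilon^3)$ in $C^{h+1}$ on a ball $\mathcal B'\subset\mathcal B$, then for small $\epsilon$
\begin{equation}\label{E:sublevel}
\operatorname{meas}\{Y\in\mathcal B':\ |n\cdot\varpi(Y)|<\epsilon^2t\}\le Ct^{1/h},\qquad n\in\Z^J\setminus\{0\},\quad t>0.
\end{equation}
Given \eqref{E:sublevel}, the tori are constructed by the scheme of Arnold \cite{Arnold63}, in its reversible form \cite{Moser,Sevryuk}. The details are in the appendix.
\end{proof}

Decreasing $\delta_0$ if necessary, we may assume that $\Lambda_0:=(1+9\delta_0^2)/(1+\delta_0^2)<2$. For $1<Z/E<\Lambda_0$, let $\omega_{E,Z}$ be the vorticity of the unique positive multiple of a profile \eqref{E:profile}, with $\delta>0$, that has energy $E$ and enstrophy $Z$.

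\begin{Theorem}\label{T:main}
There are absolute constants $\Lambda_0>1$ and $N_0$ such that the following holds for every integer $N\ge N_0$, almost every $\Lambda\in(1,\Lambda_0)$, every $E>0$, and $Z=\Lambda E$. For each $\eta>0$ there is a set of initial data of positive $\mu_{E,Z}$-measure for which the solution of \eqref{E:euler} is quasi-periodic and satisfies
\[
\|\omega(t)-\omega_{E,Z}\|_{L^2}<\eta\sqrt E\qquad\text{for all }t\in\R.
\]
In particular, $\mu_{E,Z}$ is not ergodic.
\end{Theorem}

\begin{proof}
It suffices to treat one value of $\eta$ at a time, from a sequence tending to zero. Write $\Lambda(\omega)=Z/E$, and let $\mathcal V$ be the set where $1<\Lambda<\Lambda_0$ and $\|\omega-\omega_{E,Z}\|_{L^2}<\eta\sqrt E$. This is an open cone, invariant under translation in $x$. Its shear flows are regular points of $\Lambda$, both among all shear flows and, when they are even, among the even ones. By \eqref{E:full} and Fubini's theorem, $\Lambda(\mathcal U\cap\mathcal V)$ has full measure in $(1,\Lambda_0)$.

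Cover $\mathcal U\cap\mathcal V$, up to a null set, by the projections of countably many balls $\mathcal B$, each projection being contained in $\mathcal U\cap\mathcal V$. Apply Proposition \ref{P:kam} to each ball, for a sequence of sufficiently small $\epsilon\to0$. Let $\mathcal G$ be the union of the resulting sets of initial data $\omega$ and of all their positive multiples. This is a Borel set. Returning to the fixed frame adds one frequency, and multiplying $\omega$ by a constant only rescales time. So all solutions starting in $\mathcal G$ are quasi-periodic and remain in $\mathcal V$.

Let $\mathcal N$ be the set of $\Lambda\in(1,\Lambda_0)$ for which $\mu_{E,\Lambda E}(\mathcal G)=0$. It does not depend on $E$. By the coarea formula, $\mathcal G\cap\Lambda^{-1}(\mathcal N)$ is a Lebesgue null set. Suppose that $\mathcal N$ has positive measure. Then, in one of the balls $\mathcal B$, the set where $\Lambda(U)\in\mathcal N$ has positive measure. As $\epsilon\to0$, the function $(\theta,Y)\mapsto\Lambda(\omega)$ converges in $C^1$ to the submersion $\Lambda(U)$. The measure of the preimage of $\mathcal N$ in $\T^J\times\mathcal B$ is therefore bounded below. For small $\epsilon$, this preimage meets the set of Proposition \ref{P:kam} in positive measure. Since $(\theta,Y)\mapsto\omega$ is a submersion, $\mathcal G\cap\Lambda^{-1}(\mathcal N)$ is not null. This contradiction proves the first claim.

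For small $\eta$, the complement of $\mathcal V$ contains a neighborhood of the rotation of $\omega_{E,Z}$ by a right angle, and so has positive $\mu_{E,Z}$-measure. The invariant set of solutions that never leave $\mathcal V$ thus has measure strictly between $0$ and $1$.
\end{proof}

\begin{Remark}
The flow $\omega_{E,Z}$ has energy $(Z-E)/8$ in the modes $(0,\pm3)$, and none in the modes $(\pm1,0)$. The time averages of the solutions in Theorem \ref{T:main} therefore violate both the complete condensation and the rotational symmetry of the microcanonical ensemble, by amounts that do not decrease as $N\to\infty$.
\end{Remark}

\begin{Remark}
We have not computed $\Lambda_0$ or $N_0$, and the theorem says nothing about larger ratios $Z/E$. It also gives no lower bound on the measure of the tori, which we expect to be extremely small for large $N$. It is thus consistent with the agreement between Kraichnan's spectrum and simulations started from typical data.
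\end{Remark}

\section{Appendix}

\textit{Completion of the proof of Proposition \ref{P:kam}.} For a system $\dot\theta=\varpi(Y)+f$, $\dot Y=g$, with $f$ even and $g$ odd in $\theta$, we use the substitution $(\theta,Y)\mapsto(\theta+F,Y+G)$, where $F$ and $G$ have mean zero and
\begin{equation}\label{E:homological}
\varpi\cdot\partial_\theta G=g,\qquad\varpi\cdot\partial_\theta F=f-[f]+(\partial_Y\varpi)G.
\end{equation}
Here $[f]$ is the mean over $\theta$, and $[g]=0$ by parity. Since $F$ is odd and $G$ is even, reversibility is preserved. The new frequency is $\varpi+[f]$, and the new error is quadratic in $f,g,F,G$ and their derivatives.

We first make the error smaller than any given power $\epsilon^s$. In \eqref{E:polar}, the Taylor coefficient of $\epsilon^k$ is a trigonometric polynomial in $\theta$, with harmonics $|n|_1\le3k$. We remove these coefficients for $k=3,\dots,s-1$ in turn, applying \eqref{E:homological} to the term of order $\epsilon^k$ only. At each stage $\varpi=\Omega+\epsilon^2TI+\mathcal O(\epsilon^3)$, so that
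\[
n\cdot\varpi=n\cdot\Omega+\mathcal O(\epsilon^2)\quad(n\notin\mathcal R),\qquad n\cdot\varpi=\epsilon^2\big(n\cdot TI+\mathcal O(\epsilon)\big)\quad(n\in\mathcal R).
\]
Only finitely many $n\neq0$ occur, and none of their leading terms vanishes identically. Let $\mathcal B'\subset\mathcal B$ be a closed ball on which these leading terms have no zeros.

For $k=3,4$, the bound $|n|_1\le3k$ persists, so no $n\in\mathcal R$ occurs by \eqref{E:order}, and $F,G=\mathcal O(\epsilon^k)$. For $k\ge5$ we have $F,G=\mathcal O(\epsilon^{k-4})$, and the new terms are of order $\epsilon^{2k-4}=\mathcal O(\epsilon^{k+1})$. The system remains analytic in $\epsilon$, and its Taylor coefficients remain trigonometric polynomials. After a change of variables within $\mathcal O(\epsilon)$ of the identity, we obtain
\[
\dot\theta=\varpi_0(Y)+\mathcal O(\epsilon^s),\qquad\dot Y=\mathcal O(\epsilon^s),\qquad\varpi_0=\Omega+\epsilon^2TI+\mathcal O(\epsilon^3),
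\]
on a complex neighborhood of $\T^J\times\mathcal B'$ that does not depend on $\epsilon$. Finitely many disjoint balls $\mathcal B'$ cover an arbitrarily large proportion of $\mathcal B$, so it is enough to treat one of them. The integer $h$ in \eqref{E:sublevel} depends only on $\mathcal B$, and we fix $s$ large in terms of $J$ and $h$.

Let $\eta_i=\epsilon^{(3/2)^i}$ and $\tau=2+h(J+1)$, and let $\sigma>0$ be small. We construct compact sets $\mathcal B'=\mathcal B_0\supset\mathcal B_1\supset\cdots$ such that, after $i$ substitutions, the system has frequency $\varpi_i$ and errors $|f|,|g|\le\eta_i^{s-1}$ on the complex domain
\[
\mathcal D_i=\big\{|\operatorname{Im}\theta|<\sigma(1+2^{-i}),\ \operatorname{dist}(Y,\mathcal B_i)<\eta_i^{\tau+2}\big\}.
\]
Suppose this has been done up to step $i$. Multiply each increment $\varpi_{k+1}-\varpi_k$, $k<i$, by a cutoff function at scale $\eta_k^{\tau+2}$ that equals $1$ on $\mathcal B_k$. By Cauchy's estimates, this extends $\varpi_i$ from $\mathcal B_i$ to a function on $\mathcal B'$ that is within $\mathcal O(\epsilon^3)$ of $\varpi_0$ in $C^{h+1}$, uniformly in $i$. In the same way, $\partial_Y\varpi_i$ is uniformly bounded on $\mathcal D_i$. Define
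\[
\mathcal B_{i+1}=\big\{Y\in\mathcal B_i:\ |n\cdot\varpi_i(Y)|\ge\eta_i^\tau\ \text{ for }0<|n|_1\le\eta_i^{-1}\big\}.
\]
By \eqref{E:sublevel}, the measure of $\mathcal B_i\setminus\mathcal B_{i+1}$ is at most $C\eta_i^{-J}(\eta_i^\tau/\epsilon^2)^{1/h}\le C\eta_i$.

Within distance $\eta_i^{\tau+2}$ of $\mathcal B_{i+1}$, these divisors have modulus at least $\eta_i^\tau/2$. Solve \eqref{E:homological} there, keeping only the harmonics $|n|_1\le\eta_i^{-1}$. Each division and each use of Cauchy's estimate costs a fixed power of $\eta_i^{-1}$. So there is a $b$, depending only on $J$ and $h$, such that $F$, $G$ and their first derivatives are at most $\eta_i^{s-1-b}$ on a domain midway between the present one and $\mathcal D_{i+1}$. On $\mathcal D_{i+1}$, the new error is at most
\[
\eta_i^{2(s-1)-3b}+\exp(-\eta_i^{-1/2}),
\]
where the second term accounts for the discarded harmonics. This is less than $\eta_{i+1}^{s-1}$ if $s-1>6b$ and $\epsilon$ is small, which completes the induction.

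Let $\mathcal B_\infty=\bigcap\mathcal B_i$, so that $\mathcal B'\setminus\mathcal B_\infty$ has measure $\mathcal O(\epsilon)$. On $\T^J\times\mathcal B_\infty$, the composed substitutions $\Theta_i$ and the frequencies $\varpi_i$ converge uniformly, to $\Theta_\infty$ and $\varpi_\infty$. Each curve $t\mapsto\Theta_\infty(\theta+t\varpi_\infty(Y),Y)$ is a quasi-periodic solution, and $\Theta_\infty$ is within $\mathcal O(\epsilon)$ of the identity. Each $\Theta_i$ is injective near $\T^J\times\mathcal B_\infty$, with Jacobian $1+\mathcal O(\epsilon)$ uniformly in $i$. Since Lebesgue measure is upper semicontinuous under Hausdorff limits of compact sets, $\Theta_\infty(\T^J\times\mathcal B_\infty)$ has measure at least $(1-\mathcal O(\epsilon))\operatorname{meas}(\T^J\times\mathcal B')$. This proves the proposition. \qed

\end{document}
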